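\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\To}{\mathbb{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Dr}{\mathbf{D}}
\newcommand{\bl}{\mathbf{b}}
\newcommand{\lo}{\mathbf{l}}
\newcommand{\me}{\mathbf{m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Drilling Bound]{Drilling simple geodesics in closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that drilling a geodesic link of total length $\ell$ out of a closed hyperbolic 3-manifold increases the volume by at most $C(e^{\ell/3}-1)$, where $C$ is a universal constant. Up to the value of $C$, this bound is attained by simple closed geodesics in manifolds of bounded volume. This answers, up to a constant factor, Agol's question of how much the volume can increase under drilling. In particular, the bound $\pi\ell$ conjectured by Bridgeman fails even when it is replaced by any subexponential function of $\ell$.
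\end{abstract}

\maketitle

\section{Introduction}

In this paper $M$ stands for a closed oriented hyperbolic 3-manifold, and $\len$ stands for length.

\begin{definition}
A geodesic link in $M$ is a finite union $L$ of disjoint simple closed geodesics. Its total length is $\len(L)$.
\end{definition}

The complement $M\setminus L$ has a complete hyperbolic metric of finite volume (see \cite{agol-drill}), and $\Vol(M\setminus L)$ is the volume of this metric.

\begin{definition}
The drilling function is
$$
\Dr(\ell)=\sup\big(\Vol(M\setminus L)-\Vol(M)\big),
$$
where the supremum is over all $M$, and all geodesic links $L\subset M$ with $\len(L)\le\ell$.
\end{definition}

The main result determines this function up to a constant factor.

\begin{theorem}\label{thm-main}
There is a constant $C>1$ such that for every $\ell>0$,
$$
C^{-1}\big(e^{\ell/3}-1\big)\le \Dr(\ell)\le C\big(e^{\ell/3}-1\big).
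$$
\end{theorem}

The lower bound needs neither several components nor large manifolds.

\begin{theorem}\label{thm-examples}
There is a constant $C>1$ with the following property. For every large integer $n$ there are a manifold $M$ with $\Vol(M)<15$ and a simple closed geodesic $\gamma\subset M$ such that
$$
|\len(\gamma)-2\log n|\le C,\qquad \Vol(M\setminus\gamma)\ge C^{-1}n^{2/3}.
$$
\end{theorem}

\begin{remark}
The upper bound also holds in cusped manifolds of finite volume. A geodesic link persists under long Dehn fillings, and the lengths and volumes involved converge.
\end{remark}

Luo--Markovi\'c \cite{l-m} and Han--Yang \cite{h-y} proved that most long closed geodesics in $M$ are simple, so every $M$ can be drilled along arbitrarily long geodesics. Bridgeman \cite{bridgeman} conjectured that drilling $\gamma$ adds at most $\pi\len(\gamma)$ to the volume. Agol \cite{agol-drill} found numerical evidence against this inequality and asked how large the increase can be. The upper bounds of Agol \cite{agol-drill}, Agol--Storm--Thurston \cite{a-s-t} and Viaggi \cite{viaggi} involve the width of an embedded collar around $\gamma$. Viaggi's bound is linear in the length when this width is bounded below. Theorem \ref{thm-main} makes no assumption on collars.

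\subsection{Notation and conventions}
The manifold $M$ is not fixed, and constants are universal unless we say otherwise. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ when $A\lesssim B\lesssim A$. We do not distinguish the complement of a link from its compact exterior.

If $Z$ is a compact oriented 3-manifold whose boundary is a (possibly empty) union of tori, then $\V(Z)$ is its simplicial volume, normalised to equal $\Vol(Z)$ when $Z$ is hyperbolic. It is additive under connected sums and under gluing along incompressible tori. It doubles when $Z$ is doubled, and it does not increase under Dehn filling \cite{gromov,thurston}.

\subsection{Plane loops and their knots}
Let $\To=\R^2/\Z^2$. Triangulate $\R^2$ with vertex set $\Z^2$ and with edges parallel to $(1,0)$, $(0,1)$ and $(1,1)$.

\begin{definition}
A piecewise smooth loop $\alpha:[0,1]\to\R^2$ based at $0$ is admissible if the following hold:
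\begin{itemize}
\item $\alpha(t)\notin\Z^2$ for $0<t<1$;
\item $\alpha$ crosses edges transversally and passes through a finite sequence of at least three triangles, of which only the first and the last have $0$ as a vertex.
\end{itemize}
The knot $K_\alpha\subset\To\times\R$ is the image of the union of $\{0\}\times[0,1]$ with the graph of $\alpha$. Its complement is denoted by $X_\alpha$.
\end{definition}

\begin{definition}
A segment $[p,p']$ with $p,p'\in\Z^2\setminus\{0\}$ is essential if $\alpha$ has different winding numbers around $p$ and $p'$. The blocking number $\bl(\alpha)$ is the least number of straight lines whose union meets every essential segment.
\end{definition}

\begin{theorem}\label{thm-knot}
If $\alpha$ is admissible and $\bl(\alpha)\ge 8$, then $X_\alpha$ is hyperbolic and $\Vol(X_\alpha)\gtrsim\bl(\alpha)$.
\end{theorem}

\subsection{Curved loops}

\begin{definition}
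An admissible loop $\alpha$ is $(H,A)$-curved if it contains a smooth arc $\beta$ with the following properties. The length of $\beta$ lies in $[H/A,AH]$, its curvature lies in $[1/(AH),A/H]$, and its tangent turns by less than $\pi/2$. The rest of $\alpha$ is at distance at least $H/A$ from the middle third of $\beta$.
\end{definition}

\begin{lemma}\label{lem-curved}
For each $A$ there are $c,H_0>0$ such that $\bl(\alpha)\ge cH^{2/3}$ for every $(H,A)$-curved loop $\alpha$ with $H\ge H_0$.
\end{lemma}

Curved loops appear when a geodesic crosses a deep Margulis tube. As one moves away from the core, one strand of the geodesic travels along a long convex curve relative to the other.

\begin{lemma}\label{lem-examples}
There is a constant $A$ such that for every large $n$ there are a manifold $M$ with $\Vol(M)<15$, a simple closed geodesic $\gamma\subset M$, and an $(n,A)$-curved loop $\alpha$, with
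$$
\len(\gamma)=2\log n+O(1),\qquad \Vol(M\setminus\gamma)\gtrsim\V(X_\alpha).
$$
\end{lemma}

The last ingredient says that no geodesic link does better than this.

\begin{theorem}\label{thm-upper}
Every geodesic link $L\subset M$ satisfies
$$
\Vol(M\setminus L)-\Vol(M)\lesssim e^{\len(L)/3}-1.
$$
\end{theorem}

\subsection{Proof of Theorems \ref{thm-main} and \ref{thm-examples}}
Take $M,\gamma,\alpha$ from Lemma \ref{lem-examples}. By Theorem \ref{thm-knot} and Lemma \ref{lem-curved},
$$
\Vol(M\setminus\gamma)\gtrsim\V(X_\alpha)\gtrsim\bl(\alpha)\gtrsim n^{2/3}
$$
for large $n$. This proves Theorem \ref{thm-examples}, and it gives $\Dr(\ell)\gtrsim e^{\ell/3}$ for all large $\ell$.

For small $\ell$, consider the $(n,1)$-fillings of a fixed one-cusped manifold. By Neumann--Zagier \cite{n-z}, both the length of the core and the volume gained by drilling it are comparable to $n^{-2}$. Hence $\Dr(\ell)\gtrsim\ell$ for small $\ell$. Since $\Dr$ is nondecreasing, the lower bound in Theorem \ref{thm-main} follows. The upper bound is Theorem \ref{thm-upper}.

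\subsection{Outline and organization}
Section 2 collects facts about Dehn filling and about geodesics in tubes.

In Section 3 we prove Theorem \ref{thm-knot} and Lemma \ref{lem-curved}. We sweep out $X_\alpha$ by twice-punctured tori and count short arcs, in the spirit of Brock \cite{brock} and Futer--Schleimer \cite{f-s}. Our surfaces are compressible, so different arcs may be homotopic in $X_\alpha$. The blocking number is designed to survive these coincidences. The exponent $2/3$ is the one in Jarn\'ik's theorem on lattice points on convex curves \cite{jarnik} (see also \cite{b-l}).

In Section 4 we prove Lemma \ref{lem-examples}. As in Kuhlmann's work \cite{kuhlmann}, the geodesics approach an arc running from a cusp to itself. Here, however, the cusp is filled, and the filling is what curves the loop $\alpha$.

Theorem \ref{thm-upper} is proved in Sections 5 and 6. We cut each Margulis tube into blocks along pairs of pants, a device taken from Agol \cite{agol-small}. To keep the coefficient of $\Vol(M)$ equal to one we use Perelman's work, as Agol--Storm--Thurston \cite{a-s-t} did for their drilling estimate.

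\section{Hyperbolic geometry background}

\subsection{Cusps and Dehn filling}
We use three facts about an oriented hyperbolic 3-manifold $Y$ of finite volume.
\begin{itemize}
\item[(F1)] On the boundary of a maximal cusp every slope has length at least $1$. The area of this torus lies between $\sqrt3/2$ and $2\Vol(Y)$.
\item[(F2)] A boundary slope of an essential surface $F$ has length at most $6|\chi(F)|$ on an embedded cusp \cite[Theorem 5.1]{agol-bounds}.
\item[(F3)] If some cusps are filled along slopes of length at least $7$, measured on disjoint cusp neighbourhoods, then the result is hyperbolic of volume at least $(1-(2\pi/7)^2)^{3/2}\Vol(Y)$ \cite[Theorem 1.1]{f-k-p}.
\end{itemize}

We call a sequence of slopes on a torus \emph{divergent} if its intersection number with each fixed slope tends to infinity.

\begin{lemma}\label{lem-unfill}
Let $Y$ be a compact irreducible oriented 3-manifold bounded by at least three tori. Fill some of the tori, but not all, along divergent sequences of slopes. If all the resulting manifolds are hyperbolic, then so is $Y$.
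\end{lemma}

\begin{proof}
Far along the sequence, each hyperbolic piece of the geometric decomposition of $Y$ stays hyperbolic. Each Seifert piece that is filled stays Seifert fibred over a base of negative Euler characteristic, because the new cone points have large order. So the tori of the decomposition stay essential, and a Seifert fibred $Y$ stays Seifert fibred. Both are excluded by the assumption.
\end{proof}

\subsection{Geodesics in a tube}
Around the geodesic of $\Ha^3$ with endpoints $0$ and $\infty$ we use cylindrical coordinates,$$
d\rho^2+\cosh^2\!\rho\,dt^2+\sinh^2\!\rho\,d\phi^2 .
$$
The isometry $\zeta\mapsto e^u\zeta$ adds $u$ to $t+i\phi$. A tube $T$ of radius $R$, with its core removed, is the product $\partial T\times(0,R]$.

Consider a geodesic arc in $T$ which misses the core and has its endpoints on $\partial T$. The function $\rho$ is strictly convex on it. So the arc consists of two \emph{strands}, the graphs of two paths $x_\pm:[\rho_0,R]\to\partial T$. The strands meet at the \emph{cap} $\rho=\rho_0$.

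\begin{lemma}\label{lem-strands}
Suppose the arc has length $\ell$. In the flat metric of $\partial T$ the following hold.
\begin{itemize}
\item[(a)] We have $x_+'=-x_-'$, and this vector turns through a total angle of at most $\pi/2$.
\item[(b)] Each of the paths $x_\pm$ has length $\lesssim e^{\ell/2}$.
\item[(c)] The coordinates of $x_\pm'$ are algebraic functions of $\sinh^2\rho$ of bounded degree.
\end{itemize}
\end{lemma}

\begin{proof}
The quantities $I_1=\dot t\cosh^2\rho$ and $I_2=\dot\phi\sinh^2\rho$ are constant along the geodesic, and
$$
\dot\rho^2=1-\frac{I_1^2}{\cosh^2\rho}-\frac{I_2^2}{\sinh^2\rho}.
$$
This gives (c). It also gives (a), since $\dot t$ and $\dot\phi$ have constant signs and the ratio $(I_1\tanh^2\rho:I_2)$ is monotone.

Along the arc, $t$ and $\phi$ change monotonically, by amounts $\Delta t$ and $\Delta\phi$ with $|\Delta\phi|<\pi$. So (b) follows from the distance formula
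$$
\sinh^2\frac{\ell}{2}=\cosh^2\!R\,\sinh^2\frac{\Delta t}{2}+\sinh^2\!R\,\sin^2\frac{\Delta\phi}{2}.
$$
\end{proof}

\begin{lemma}\label{lem-relative}
Let $G$ be the geodesic with endpoints $\zeta$ and $e^v\zeta$, where $0<|v|\le1$, and put $\xi=\sinh(v/2)$.
\begin{itemize}
\item[(a)] The geodesics $G$ and $e^uG$ cross if and only if $\sinh^2(u/2)/\xi^2\in(0,1)$.
\item[(b)] In the coordinate $t+i\phi$, the difference $x_+-x_-$ of the strands of $G$ runs along the curve
$$
u(\theta)=2\operatorname{arcsinh}(\theta\xi),\qquad 0\le\theta<1.
$$
If $\xi^2\notin\R$, this curve has nonzero curvature for $\theta>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Geodesics with endpoints $a,b$ and $c,d$ cross if and only if
$$
\frac{(a-c)(b-d)}{(a-b)(c-d)}\in(0,1).
$$
In our case this cross-ratio equals $\sinh^2(u/2)/\xi^2$, which proves (a).

If $u=x_+(\rho)-x_-(\rho)\neq0$, then $G$ and $e^uG$ cross. This difference moves injectively from $0$ towards $v$, so it follows the stated curve. Finally $u'=2\xi(1+\theta^2\xi^2)^{-1/2}$, and hence
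$$
\frac{d}{d\theta}\arg u'=-\frac{\theta\operatorname{Im}\xi^2}{|1+\theta^2\xi^2|^2}.
$$
\end{proof}

\section{The volume of $X_\alpha$}

This section proves Theorem \ref{thm-knot} and Lemma \ref{lem-curved}.

\subsection{Connectors and their labels}
For $0<t<1$, the level $\To\times\{t\}$ meets $X_\alpha$ in a torus with two punctures, $o=0$ and $x=\alpha(t)$. We identify all these surfaces with one surface $S$, using an isotopy of $\To$ which fixes $o$ and pushes $x$ along $\alpha$.

A \emph{connector} is an embedded arc in $S$ from $x$ to $o$, up to isotopy. Its lift to $\R^2$ starting at $\alpha(t)$ ends at a lattice point, which we call its \emph{label}. The label does not depend on $t$.

Let $\delta_-$ and $\delta_+$ be the short straight connectors at levels close to $0$ and to $1$. Both have label $0$. In $X_\alpha$ both are homotopic into the boundary torus of $K_\alpha$.

A \emph{lattice line} is a line through two points of $\Z^2$. Two parallel lattice lines are \emph{adjacent} if no lattice point lies strictly between them.

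\begin{lemma}\label{lem-polygon}
Let $\delta_-=\delta_0,\dots,\delta_N=\delta_+$ be connectors, with consecutive ones distinct and disjoint. Then their labels satisfy $\nu_i\ne\nu_{i+1}$.

Let $\mathcal L$ be a family of lines. Suppose each segment $[\nu_i,\nu_{i+1}]$ lies either on a line of $\mathcal L$, or in the closed strip between two adjacent lattice lines of $\mathcal L$. Then $\bl(\alpha)\le|\mathcal L|$.
\end{lemma}

\begin{proof}
The union $\delta_i\cup\delta_{i+1}$ is an embedded loop in $\To$ through $o$. It does not bound a disc, since the two connectors are not isotopic. So it is isotopic, relative to $o$, to a closed geodesic, which lifts to $[\nu_i,\nu_{i+1}]$. In particular $\nu_i\neq\nu_{i+1}$.

The lifts of $\delta_-$ and $\delta_+$ together form a loop homotopic to $\alpha$ without crossing lattice points. Hence $\alpha$ and the closed polygon $\nu_0\dots\nu_N$ have the same winding number around each lattice point off the polygon. Every essential segment therefore meets the polygon. If a segment with lattice endpoints meets the closed strip between two adjacent lattice lines, then it meets one of these lines. The lemma follows.
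\end{proof}

Let $a\subset S$ be a nonseparating simple closed curve, with class $e\in\Z^2$. Each component of the preimage of $\To\setminus a$ contains the lattice points of exactly one line parallel to $e$. So the labels of all connectors disjoint from $a$ lie on one lattice line, which we denote by $\mathcal L(a)$.

Suppose $a$ and $a'$ are disjoint, nonseparating and not isotopic. Then $a\cup a'$ separates $x$ from $o$. There are two connectors, one crossing only $a$ and one crossing only $a'$, whose union is a loop meeting $a$ once. Therefore $\mathcal L(a)$ and $\mathcal L(a')$ are adjacent.

\subsection{Hyperbolicity}
An essential separating curve in $S$ surrounds a unique connector. Let $c_\pm$ be the curves surrounding $\delta_\pm$.

\begin{lemma}\label{lem-hyperbolic}
If $\bl(\alpha)\ge8$, then $X_\alpha$ is hyperbolic.
\end{lemma}

\begin{proof}
Consider a path of length $d$ from $c_-$ to $c_+$ in the curve graph of $S$. No two consecutive curves are both separating. If a separating curve is disjoint from a nonseparating curve $a$, then so is its connector. By surgery on arcs, any two connectors disjoint from $a$ are joined by a sequence of such connectors with consecutive ones disjoint.

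We thus obtain a sequence as in Lemma \ref{lem-polygon}, where $\mathcal L$ consists of the lines $\mathcal L(a)$ for the nonseparating curves $a$ of the path. Hence $d\ge\bl(\alpha)-1\ge7$.

Fill both ends of $\To\times\R$ with solid tori, in any way. Then $K_\alpha$ is in one-bridge position with respect to a Heegaard torus. In a solid torus with a trivial arc, there is a unique nonseparating compressing disc missing the arc, and every separating one is disjoint from it (see \cite{saito}). So the two disc sets lie within distance $2$ of $c_-$ and of $c_+$, and the bridge distance is at least $3$.

By Bachman--Schleimer \cite{b-s}, a knot of bridge distance at least $3$ in a closed orientable 3-manifold is hyperbolic. In particular $K_\alpha$ does not lie in a ball in $\To\times\R$, so $X_\alpha$ is irreducible. Now apply Lemma \ref{lem-unfill}.
\end{proof}

\subsection{A path of hyperbolic structures}
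From now on $X_\alpha$ is hyperbolic. By a \emph{horoball} we mean a lift to $\Ha^3$ of the maximal cusp around $K_\alpha$.

Since $\alpha$ is a closed loop, the lifts of $K_\alpha$ to $\R^2\times\R$ are permuted freely by $\Z^2$. So each horoball $B$ has an index $\iota(B)\in\Z^2$, and differences of indices are invariant under $\pi_1(X_\alpha)$.

The inclusion $S\subset X_\alpha$ assigns a horoball $B_p$ to each cusp point $p$ of the universal cover of $S$. If a lifted connector runs from $p$ to $q$, then $\iota(B_q)-\iota(B_p)$ is its label. For a lifted arc from $x$ to $x$, this difference is the class of the arc in $\Z^2$.

\begin{lemma}\label{lem-path}
There is a continuous path $\sigma_s$, $0\le s\le1$, of complete hyperbolic structures of finite area on $S$ with the following properties. Give both punctures the horocycles of length $1$.
\begin{itemize}
\item[(a)] For all $s$ and all cusp points $p,q$, the distance from $B_p$ to $B_q$ is at most the $\sigma_s$-distance between the horodiscs at $p$ and $q$.
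\item[(b)] The unique shortest connector is $\delta_-$ for $s=0$, and $\delta_+$ for $s=1$. In both cases its length is less than $2$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Penner's lambda lengths \cite{penner}. Put $\lambda(p,q)=e^{d(B_p,B_q)/2}$ if $B_p\neq B_q$, and $\lambda(p,q)=0$ otherwise. These numbers are absolute values of $2\times2$ determinants, so they satisfy the Ptolemy inequality
\begin{equation}\label{eq-ptolemy}
\lambda(p,q)\lambda(p',q')\le\lambda(p,p')\lambda(q,q')+\lambda(p,q')\lambda(q,p').
\end{equation}
A hyperbolic structure on $S$ with a choice of horocycles has its own lambda lengths $\lambda'$. These can be prescribed freely on the edges of an ideal triangulation. They satisfy (\ref{eq-ptolemy}) with equality when the geodesics $pq$ and $p'q'$ cross.

\smallskip
\emph{One flip.} Consider five arcs which cut $S$ into two triangles and a quadrilateral, and suppose $\lambda>0$ on them. Consider the structures with $\lambda'=\lambda$ on the five arcs and $\lambda'\ge\lambda$ on both diagonals of the quadrilateral. By (\ref{eq-ptolemy}) they form a nonempty interval. If $\lambda>0$ on a diagonal, then at one end of this interval $\lambda'=\lambda$ on that diagonal.

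We claim that $\lambda'(p,q)\ge\lambda(p,q)$ for all $p,q$ and all structures in the interval. Use induction on the number of lifts of the five arcs crossed by $pq$. If there are none, then $pq$ is a side or a diagonal of a cell. Otherwise let $p'q'$ be one of them. The four geodesics on the right of (\ref{eq-ptolemy}) have fewer crossings, and $\lambda'(p',q')=\lambda(p',q')>0$. The claim follows.

Let $pq$ be a lift of one of the five arcs, and let $\mu$ generate the stabiliser of $p$. The horocycle at $p$ has length
$$
\frac{\lambda'(q,\mu q)}{\lambda'(p,q)\lambda'(p,\mu q)}\ge\frac{\lambda(q,\mu q)}{\lambda(p,q)\lambda(p,\mu q)}.
$$
The right side is the length of the meridian of $K_\alpha$, which is at least $1$ by (F1). Shrinking the horocycles to length $1$ only increases distances. So (a) holds on the whole interval.

\smallskip
\emph{The sequence of flips.} While $\alpha(t)$ lies in a lattice triangle $PQR$, triangulate $S$ by the three lattice edges and the straight connectors $xP$, $xQ$, $xR$. When $\alpha$ crosses into the triangle $PQR'$, perform two flips: first replace $PQ$ by $xR'$, and then replace $xR$ by $PQ$. At the first crossing $R=0$, and we omit the first flip. At the last crossing $R'=0$, and we omit the second flip.

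Since $\alpha$ is admissible, in every remaining flip each of the five fixed arcs joins horoballs with different indices. So $\lambda>0$ on them, and the corresponding intervals join into a path.

\smallskip
\emph{The ends.} In the first flip one diagonal is $xR=\delta_-$, and the horoballs at its two ends coincide. So $\lambda(\delta_-)=0$, and $\lambda'(\delta_-)=\epsilon$ can be taken arbitrarily small. Moreover $\lambda(xP)=\lambda(RP)$ and $\lambda(xQ)=\lambda(RQ)$.

In a corner of a triangle, the horocycle has length equal to the lambda length of the opposite side divided by those of the two adjacent sides. Hence, before shrinking, both horocycles have length $2/\epsilon+O(1)$. Denote these lengths by $h_x$ and $h_o$. The trace of a product of two parabolics gives
$$
2\cosh\big(\len(c_-)/2\big)=h_xh_o\epsilon^2-2\longrightarrow2\qquad(\epsilon\to0).
$$
After shrinking, the length of $\delta_-$ tends to $\log4$. Every other connector crosses the collar of $c_-$, so its length tends to infinity, uniformly. We start the path at a small value of $\epsilon$, and treat the other end in the same way.
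\end{proof}

\subsection{Proof of Theorem \ref{thm-knot}}
Fix a large constant $C_0$. Consider the ordered triples $(B,B',B'')$ of horoballs which are not all equal and are pairwise within distance $C_0$. The members of such a triple lie within bounded distance of a point of $\partial B$. A ball of bounded radius meets boundedly many horoballs. By (F1), the cusp torus is covered by $\lesssim\Vol(X_\alpha)$ unit discs. So there are $\lesssim\Vol(X_\alpha)$ triples modulo $\pi_1(X_\alpha)$.

For each triple put $\nu=\iota(B')-\iota(B)$ and $\nu'=\iota(B'')-\iota(B)$. Let $\mathcal L$ consist of the following lines, taken over all triples:
\begin{itemize}
\item the line through $\nu$ and $\nu'$, if $\nu\ne\nu'$;
\item the line $\nu+\R\nu'$ and the two lattice lines adjacent to it, if $\nu'\ne0$.
\end{itemize}
Then $|\mathcal L|\lesssim\Vol(X_\alpha)$. It remains to check the hypothesis of Lemma \ref{lem-polygon}.

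Let $d(s)$ be the length of a shortest connector for $\sigma_s$. Only finitely many connectors are ever shortest, each on a closed set of parameters. So there is a sequence from $\delta_-$ to $\delta_+$ in which any two consecutive connectors $\delta,\delta'$ are distinct and are both shortest for some $\sigma_s$. Being minimising geodesics between two horodiscs, they are disjoint. Fix a large constant $d_0>2$, chosen before $C_0$.

Suppose $d(s)\le d_0$. Lift $\delta$ and $\delta'$ so that they start on the same horocycle, at distance at most $1$. By Lemma \ref{lem-path}(a), the horoballs at their ends form one of our triples. So the line through their labels is in $\mathcal L$.

Suppose $d(s)>d_0$. The thick-thin decomposition shows that $x$ and $o$ are separated by two very short geodesics $a$ and $a'$. The complements of their standard collars have bounded diameter outside the cusps. So a shortest connector crosses only one of $a,a'$, and the labels of $\delta$ and $\delta'$ lie on $\mathcal L(a)\cup\mathcal L(a')$.

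The pair $\{a,a'\}$ is constant on each component of $\{d\ge d_0\}$. Since $d(0)<d_0$, the component containing $s$ has an endpoint where $d=d_0$. At this endpoint there is a connector of length $d_0$ whose label $\nu$ lies on $\mathcal L(a)\cup\mathcal L(a')$. The pair of pants containing $x$ also contains an arc of bounded length from $x$ to $x$, whose class $e$ is that of $a$ up to sign. These two arcs give one of our triples. Thus $\mathcal L$ contains $\nu+\R e$ and its two neighbours, and so it contains both $\mathcal L(a)$ and $\mathcal L(a')$.

Lemma \ref{lem-polygon} now gives $\bl(\alpha)\le|\mathcal L|\lesssim\Vol(X_\alpha)$. \qed

\subsection{Proof of Lemma \ref{lem-curved}}
Here constants depend on $A$. Put $w=H^{1/3}$. Given a direction $\theta$, write vectors in components parallel and perpendicular to $\theta$, and set
$$
|y|_\theta^2=(y_\parallel/w)^2+(w\,y_\perp)^2.
$$
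This norm has the standard area form. Call $\theta$ \emph{good} if $|e|_\theta\ge\kappa$ for every nonzero $e\in\Z^2$.

If $|e|_\theta<\kappa$, then $|e|\le\kappa w$, and $\theta$ is within $O(\kappa/(w|e|))$ of the direction of $\pm e$. Summing over $e$, we see that the directions which are not good have measure $O(\kappa^2)$. Fix $\kappa$ so small that the tangent direction is good on at least half of the middle third of $\beta$. In this part choose $\gtrsim H/w=H^{2/3}$ points which are pairwise at least $w$ apart.

Let $q$ be one of them, with tangent direction $\theta$. In the norm $|\cdot|_\theta$ the lattice has covolume $1$ and no vector shorter than $\kappa$, so its covering radius is bounded. Use the coordinates $(y_\parallel/w,\,w\,y_\perp)$ centred at $q$. On any fixed bounded range, and for large $H$, the arc $\beta$ is a graph which is tangent to the first axis and has second derivative $\lesssim w^3/H=1$.

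So there are lattice points at bounded distance from $q$ lying strictly above and strictly below this graph. The segment $I_q$ joining them crosses $\beta$ algebraically once and misses the rest of $\alpha$. Therefore it is essential. In the Euclidean metric, each point of $I_q$ is within $O(1/w)$ of a point of $\beta$ at distance $O(w)$ from $q$.

The curvature of $\beta$ is $\asymp1/H$. Hence the points of $\beta$ within $O(1/w)$ of a given line form boundedly many arcs, each of length $O(\sqrt{H/w})=O(w)$. So a line meets boundedly many of the segments $I_q$, and $\bl(\alpha)\gtrsim H^{2/3}$. \qed

\section{Simple geodesics crossing a deep tube}

In this section we prove Lemma \ref{lem-examples}. The manifolds $M$ are Dehn fillings of one manifold with five cusps. Filling the first cusp creates the tube. The other four are used to make the geodesic simple.

\subsection{The cusped manifold}
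Let $M_0$ be the complement in $S^3$ of a closed chain of four rings together with its axis, obtained as a fourfold cyclic cover of the Whitehead link complement. Then $\Vol(M_0)=4\cdot3.66\ldots<15$, and the same bound holds for all its hyperbolic fillings. Denote the axis by $R_0$, one ring by $R_1$, its neighbours by $R_2$ and $R_3$, and the last ring by $R_4$.

The ring $R_1$ bounds a disc punctured once by each of $R_2$ and $R_3$. This is a totally geodesic thrice-punctured sphere $P$. Let $\lo$ be its boundary slope on the cusp $R_1$, and let $\me$ be the meridian of $R_1$. We normalise so that
$$
\lo=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\me=\begin{pmatrix}1&\tau\\0&1\end{pmatrix},\qquad
h=\begin{pmatrix}1&0\\-4&1\end{pmatrix}.
$$
Here $\pi_1(P)=\langle\lo,h\rangle$, and $h$ and $\lo h$ are meridians of $R_3$ and $R_2$.

The vertical geodesics over $-1/4=h(\infty)$ and $1/4=h^{-1}(\infty)$ project to the same simple arc $\omega\subset P$. It runs from $R_1$ to itself and encloses the puncture $R_3$.

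We need one fact about deformations. If one cusp of the Whitehead link complement is deformed and the other is kept complete, then the shape of the complete cusp is not constant \cite[Section 6]{n-r}. Lifting to $M_0$, we see that $\tau$ is not constant when only the cusp $R_0$ is deformed.

\subsection{Filling the first cusp}
Choose $k\in\{1,2\}$ so that $\tau/(1+k\tau)$ is not purely imaginary. This number is also not real. Fix a small $\eta>0$, to be specified below.

Let $M_1$ be the result of filling $R_1$ along the slope $s=\lo^n\me^{kn+1}$. For large $n$ it is hyperbolic and close to $M_0$. The logarithmic holonomies $u_\lo,u_\me$ satisfy
$$
nu_\lo+(kn+1)u_\me=2\pi i,\qquad u_\me/u_\lo\to\tau .
$$
Put $j=\lfloor\eta n\rfloor$, and let $\gamma$ be the closed geodesic of the element $\me^jh$.

Normalise the holonomy so that it converges to that of $M_0$, and $\lo(z)=e^{u_\lo}z+1$. In the coordinate $\zeta=1+(e^{u_\lo}-1)z$, the core of the new tube has endpoints $0$ and $\infty$. We have
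$$
ju_\me\to v_\infty=\frac{2\pi i\,\eta\,\tau}{1+k\tau}.
$$
So $\me^j$ is an affine map of $z$ whose linear part converges and whose translation part has size $\asymp n$. Hence $|\operatorname{tr}(\me^jh)|\asymp n$, that is,
\begin{equation}\label{eq-length}
\len(\gamma)=2\log n+O(1).
\end{equation}
It also follows that the fixed points of $\me^jh$ are $\frac14+o(1)$ and $\me^j\big(-\frac14+o(1)\big)$. Their ratio in the coordinate $\zeta$ is $e^v$, with $v\to v_\infty$.

Choose the tube $T$ around the core so that $\partial T$ converges to a small horospherical torus which $\omega$ crosses only twice. Then $\gamma$ consists of one arc in $T$ and one embedded arc outside $T$, and the latter converges to the truncated arc $\omega$.

Identify the lattice $\Z u_\lo+\Z u_\me$ with $\Z^2$. Let $\beta\subset\R^2$ be the curve traced by the difference of the two strands in $T$. It runs from $0$ to $(-\frac12,j)+o(1)$. By Lemma \ref{lem-relative}, the curve $\beta/n$ converges smoothly to a linear image of the curve $2\operatorname{arcsinh}(\theta\sinh(v_\infty/2))$.

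For small $\eta$, our choice of $k$ ensures that $\sinh^2(v_\infty/2)$ and $\sinh(v_\infty/2)/v_\infty$ are not real. So the limit curve has nonzero curvature away from its initial point. Its initial direction is close to $(0,1)$ but different from it, and its total turning is small. Moreover
\begin{equation}\label{eq-eta}
\len(\beta)\le C\eta n,
\end{equation}
with $C$ independent of $\eta$.

\subsection{Making the geodesic simple}
The geodesic $\gamma$ is simple if and only if $\beta$ contains no lattice point other than $0$. We arrange this by filling the other four cusps.

\begin{lemma}\label{lem-simple}
For each large $n$ there are divergent sequences of slopes on the four cusps of $M_1$ such that $\gamma$ is simple in all the resulting closed manifolds.
\end{lemma}

\begin{proof}
The deformations of $M_1$ are parametrised by the logarithmic holonomies $z=(z_0,z_2,z_3,z_4)$ of the four meridians \cite{n-z,thurston}. We have $\operatorname{tr}h=2\cosh(z_3/2)$ and $\operatorname{tr}\lo h=-2\cosh(z_2/2)$.

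As $n\to\infty$, the function $u_\me/u_\lo$ converges to the cusp shape $\tau(z)$ on a fixed neighbourhood of $z=0$. So for large $n$ it depends nontrivially on $z_0$, and by the filling equation so does $u_\lo$. Hence the functions $u_\lo$, $\operatorname{tr}h$ and $\operatorname{tr}\lo h$ have independent differentials at a generic point.

Write $\me^jh$ as a matrix in the coordinate $\zeta$, with diagonal entries $a$ and $d$. Then
$$
\sinh^2\frac v2=\frac{(a+d)^2-4}{4(1-ad)}.
$$
When $u_\lo$ is fixed, $(a,d)$ is an invertible linear function of $(\operatorname{tr}h,\operatorname{tr}\lo h)$. So $v$ can be varied while $u_\lo$ and $u_\me$ stay fixed.

For each of the finitely many nonzero $\nu\in\Z^2$ within distance $1$ of $\beta$, put
$$
f_\nu(z)=\frac{\sinh^2\big((\nu_1u_\lo+\nu_2u_\me)/2\big)}{\sinh^2(v/2)}.
$$
This function is holomorphic near $0$, and we have just seen that it is not constant. Thus $F=\prod_\nu\operatorname{Im}f_\nu$ is a nonzero real analytic function. By Lemma \ref{lem-relative}(a), $\gamma$ is simple in any filling with $z$ small and $F(z)\neq0$.

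The filling with coefficients $(p_i,q_i)$ has $z_i=(2\pi\sqrt{-1}+o(1))/(p_i+q_i\tau_i)$, where the $\tau_i$ are the cusp shapes of $M_1$. So fillings approach $0$ tangentially to any generic real ray in $\C^4$, and along such a sequence the slopes are divergent. Choose a ray on which the lowest order homogeneous part of $F$ does not vanish.
\end{proof}

Let $M$ be a manifold far along this sequence. The estimates (\ref{eq-length}) and (\ref{eq-eta}), and the description of $\beta$, remain valid in $M$.

Removing the five cores from $M$ gives $M_0$, so $\gamma$ defines a knot $K\subset M_0$. Its isotopy class depends only on the sides on which $\beta$ passes finitely many lattice points. After passing to a subsequence, this class is constant.

Put $Y=M_0\setminus K$. It is irreducible, since $K$ is essential in $M_0$. Filling its cusps $R_0,R_2,R_3,R_4$ gives the complement of a geodesic link in $M$, namely $\gamma$ together with the core of $T$. By Lemma \ref{lem-unfill}, $Y$ is hyperbolic.

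\subsection{Proof of Lemma \ref{lem-examples}}
We show that $\Vol(M\setminus\gamma)\gtrsim\Vol(Y)\ge\V(X_\alpha)$ for a curved loop $\alpha$.

Place $P$ so that in $T$ it is the product of a straight curve of slope $\lo$ with the radial interval. Outside $T$, after a small perturbation, it meets $K$ a bounded number of times. Each strand of $K$ projects to a convex arc of half the length of $\beta$. By (\ref{eq-eta}), $P$ therefore meets $K$ at most $C\eta n$ times.

Now take a Thurston norm minimising surface in $Y$ homologous to $P\setminus K$. It is essential, it has $|\chi|\le C\eta n+1$, and it has boundary of slope $\lo$ on $R_1$. By (F2), the length of $\lo$ on the maximal cusp $R_1$ of $Y$ is $O(\eta n)$. The slopes $s$ and $\lo$ intersect $kn+1$ times, so (F1) gives
$$
\len(s)\ge\frac{\sqrt3}{2}\cdot\frac{kn+1}{\len(\lo)}\ge\frac{c}{\eta},
$$
with $c$ independent of $\eta$. We fix $\eta\le c/7$. The other four slopes are long in $Y$ when $M$ is far enough along the sequence. By (F3), $\Vol(M\setminus\gamma)\gtrsim\Vol(Y)$.

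Next we fill $Y$ differently. Filling $R_0$ and $R_4$ along their meridians turns $M_0$ into the complement of an open chain of three rings. This is $P\times S^1$, with fibre $\me$. Then fill $R_3$ along a slope which meets the fibre once. The result is a circle bundle over an annulus, so it is $\To\times\R$.

The arc $\omega$ projects to an arc which cuts a disc off this annulus. Extend $\omega$ to a section over the disc. This shows that $\omega$ is parallel to a straight segment in $\partial T$ with displacement $(\frac12,j')$. As the filling slope varies, $j'$ takes every integer value. We choose $j'=-j$.

With this choice $K$ becomes the knot $K_\alpha$, where $\alpha$ is $\beta$ followed by the straight segment back to $0$. Hence $\Vol(Y)\ge\V(X_\alpha)$.

The closing segment runs in the strip $(-1,0)\times\R$, so it contains no lattice point in its interior. Near $0$ the loop $\alpha$ is close to two straight segments, each crossing one triangle from $0$ to the opposite edge. So $\alpha$ is admissible for large $n$, after a slight perturbation to make it transverse to the edges. The subarc $\frac13\le\theta\le\frac23$ of $\beta$ shows that $\alpha$ is $(n,A)$-curved with $A$ independent of $n$. \qed

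\section{Tangles in a Margulis tube}

In this section we bound the complexity of any collection of geodesic arcs in a tube. Throughout, $T$ is a tube whose flat boundary torus has systole $\asymp1$. We write $\partial T=\R^2/\Lambda$ and denote its area by $\mathcal A$, so that $\mathcal A\gtrsim1$.

\subsection{Pairs of pants on the level tori}
For a primitive vector $e\in\Lambda$, the map
$$
y_e:\partial T\to\R/\Z,\qquad y_e(x)=\det(e,x)/\mathcal A,
$$
is a fibration with fibres of slope $e$.

Suppose finitely many points of a torus have distinct images under a fibration $y$. Choose disjoint annuli, each a union of fibres and each containing one of the points. Removing the points leaves pairs of pants, which we call the \emph{$y$-pants}.

Gluing along pairs of pants is cheap, because a homeomorphism between oriented pairs of pants is determined up to isotopy by how it matches the cuffs.

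\begin{lemma}\label{lem-adapter}
Up to isotopy, any two triangulations of a pair of pants $P$ with at most $m$ triangles are the two ends of a triangulation of $P\times[0,1]$ with $O(m)$ tetrahedra.
\end{lemma}

\begin{proof}
In each triangulation choose a tripod in the dual graph which joins the three cuffs. The boundary of its neighbourhood gives three disjoint seams crossing each edge at most twice. After an isotopy the two systems of seams agree. The products of the seams with $[0,1]$ cut $P\times[0,1]$ into two balls. Triangulate the vertical faces by coning, and then cone the balls.
\end{proof}

Let $e_0$ be a shortest nonzero vector of $\Lambda$, and let $y$ be any fibration which is $C^1$-close to $y_{e_0}$.

\begin{lemma}\label{lem-tube}
Consider $k\ge1$ disjoint geodesic arcs in $T$ which miss the core, and whose endpoints lie on $\partial T$ and have distinct images under $y$. Let $\ell_1\ge\ell_2\ge\dots$ be their lengths, with $\ell_2=0$ if $k=1$.

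Then there is a link $J$, disjoint from the arcs and consisting of essential curves on level tori, with the following property. The complement in $T$ of the core, the arcs and $J$ has a triangulation with
$$
\lesssim k^{C}e^{(\ell_1+\ell_2)/3}
$$
tetrahedra, in which the $y$-pants on $\partial T$ are subcomplexes.
\end{lemma}

\subsection{Choosing the slopes}
Put $H_i=e^{\ell_i/2}$, and
$$
N=\big\lceil H_1^{2/3}+(H_1H_2)^{1/2}\big\rceil,\qquad w=H_1/N.
$$
Then $H_2\le N\lesssim e^{(\ell_1+\ell_2)/3}$, and $w\ge1/3$, and $w^2\le N$.

By Lemma \ref{lem-strands} we can cut $(0,R]$ into $O(kN)$ intervals $I$ such that on each of them:
\begin{itemize}
\item the strands of the first arc have length at most $w$, and their common direction turns by at most $1/N$;
\item all other strands have length at most $H_2/N$.
\end{itemize}
For each $I$ choose a direction tangent to the strands of the first arc at some level of $I$. Below the cap of that arc, keep the last direction. Using components parallel and perpendicular to this direction, define
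$$
|x|_I^2=(x_\parallel/w)^2+(w\,x_\perp)^2.
$$

Over $I$, every strand has length $O(1)$ in this norm. For the first arc this holds because $w^2/N\le1$. For the others it holds because $wH_2/N=H_1H_2/N^2\le1$ and $H_2/(wN)\le3$. The norms of consecutive intervals are uniformly equivalent, again because $w^2/N\le1$.

Let $e_I$ be a shortest nonzero vector of $\Lambda$ for $|\cdot|_I$. This norm has the standard area form, so $|e_I|_I\le2\sqrt{\mathcal A}$ by Minkowski's theorem. We draw two conclusions.
\begin{itemize}
\item[(i)] Over $I$, the function $y_{e_I}$ has total variation $O(\mathcal A^{-1/2})=O(1)$ along each strand.
\item[(ii)] For consecutive intervals $I,I'$, the slopes $e_I$ and $e_{I'}$ have intersection number $|\det(e_I,e_{I'})|/\mathcal A=O(1)$.
\end{itemize}
We also join the flat norm of $\partial T$ to the norm of the top interval, changing $w$ by a factor of at most $2$ at each step. This joins $e_0$ to the top slope by $O(N)$ slopes, and consecutive ones have bounded intersection number.

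\subsection{Proof of Lemma \ref{lem-tube}}
We move from $\partial T$ towards the core, keeping a fibration on the level torus. In a thin collar of $\partial T$, where we may assume that the strands are stationary, we first interpolate linearly from $y$ to $y_{e_0}$. We then pass through the slopes joining $e_0$ to the top slope. After that we use $y_{e_I}$ over $I$.

The associated pairs of pants move by an isotopy, except at three kinds of events:
\begin{itemize}
\item[(1)] a crossing, where two strands have the same image under the fibration;
\item[(2)] a cap;
\item[(3)] a change of slope.
\end{itemize}
By Lemma \ref{lem-strands}(c), the difference of the values of $y_{e_I}$ on two strands has boundedly many intervals of monotonicity. By (i), two strands therefore cross $O(1)$ times over $I$. The same holds during the initial interpolation. Here we have used a small isotopy to make the crossings transverse and to put all events on distinct levels. In total there are $O(k^3N)$ events.

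Choose a level between each two consecutive events. On it, choose one fibre between each two neighbouring punctures. These fibres form the link $J$. The pairs of pants on the chosen levels cut the complement of the core, the arcs and $J$ into blocks, one for each event.

A block of type (1) or (2) lies in a circle bundle over an annulus, and its strands project to a standard diagram with at most one crossing. A fibre preserving homeomorphism moves the strands to standard heights over this diagram. So the block, together with the pairs of pants on its boundary, has a triangulation with $O(k)$ tetrahedra. This is true however many times the strands wind around the fibre.

In a block of type (3) the strands are vertical. By (ii), there is a basis of $\Lambda$ in which both slopes have bounded coordinates. The $O(k)$ straight curves of these two slopes which bound the pairs of pants, or pass through the punctures, cut the torus into $O(k^2)$ cells. So this block has a triangulation with $O(k^2)$ tetrahedra.

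Gluing the blocks by Lemma \ref{lem-adapter} gives a triangulation with $\lesssim k^CN$ tetrahedra. \qed

\section{Proof of Theorem \ref{thm-upper}}

\subsection{The thick part}
Fix small constants $\mu_2\ll\mu_1$. From now on a \emph{tube} is a component of the $\mu_1$-thin part of $M$ whose core is shorter than $\mu_2$. Let $E$ be the closure of the complement of the tubes.

By the standard estimates for Margulis tubes, the constants can be chosen so that the following hold. Each tube has radius at least $10$, and its boundary has systole $\asymp1$. Distinct lifts of tubes are at distance at least $1$. The injectivity radius is $\gtrsim1$ on the $1$-neighbourhood of $E$.

By Breslin's theorem \cite{breslin}, the $\frac12$-neighbourhood of $E$ is covered by a triangulation with geodesic tetrahedra which are uniformly bi-Lipschitz to the regular Euclidean one. We call such tetrahedra \emph{thick}. After subdividing if necessary, we may assume that their circumradii are at most $1/100$.

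\subsection{The cost of a local modification}
We use the following consequence of Perelman's work. For every Riemannian metric on a closed oriented 3-manifold $Z$,
\begin{equation}\label{eq-perelman}
\V(Z)\le\int_Z\left(\frac{\max(-\operatorname{scal},0)}{6}\right)^{3/2}d\operatorname{vol}.
\end{equation}
Indeed, if $\V(Z)>0$, then the Yamabe invariant of $Z$ is $-6\V(Z)^{2/3}$ \cite[Section 93]{k-l}. By H\"older's inequality, the Yamabe constant of a metric is at least $-\|\max(-\operatorname{scal},0)\|_{3/2}$.

Let $M^-$ be obtained from $M$ by removing the open $1$-neighbourhoods of the cores of some tubes. Let $\ell_0$ be the total length of these cores.

\begin{lemma}\label{lem-local}
Let $Z$ be a compact oriented 3-manifold bounded by tori. Suppose it is obtained from $M^-$ by deleting some tetrahedra within distance $\frac14$ of $E$, and inserting $m$ new ones, which are glued simplicially to each other and to the remaining ones. Then
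$$
\V(Z)\le\Vol(M)+O(m+\ell_0).
$$
\end{lemma}

\begin{proof}
Cone off the new boundary tori. Take a barycentric subdivision relative to the old tetrahedra, so that each new tetrahedron meets their union in at most one simplex. Give length $1$ to every edge which does not belong to an old tetrahedron.

By the bound on circumradii, each new tetrahedron can now be realised as a thick hyperbolic tetrahedron. We obtain a metric of volume at most $\Vol(M)+O(m)$. It is smooth and hyperbolic outside the 1-skeleton $G$ of the new tetrahedra. There are $O(m)$ tetrahedra meeting $G$, and all of them are thick.

Fix a small universal $r>0$. On the $r$-ball around a vertex of $G$, the metric has the form $d\rho^2+\sinh^2\!\rho\,g_{\mathrm{link}}$. Remove the ball of radius $r/2$, and replace $\sinh\rho$ by a fixed function which is constant near $r/2$ and equal to $\sinh\rho$ near $r$. In the same way, make the metric a product near each boundary torus of $M^-$, changing it only where $1\le\rho\le2$.

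Now double along the whole boundary. We obtain a closed manifold $Z_1$ with $\V(Z_1)=2\V(Z)$. Its metric is singular only along the link formed by the doubled edges of $G$.

Near each component of this link the metric has the form $g+f^2d\phi^2$, where $\phi$ is the angle around the component. The pair $(g,f)$ depends only on the length of the edge, so it belongs to a fixed compact family. Remove a thin tube of fixed radius around each component. Change $(g,f)$ so that the metric is a product near the new boundary, and double again. The curvature in the changed region is bounded independently of the cone angle. Its volume is at most a constant times the cone angle, and the cone angles add up to $O(m)$.

The result is a smooth closed manifold $Z_2$. Since drilling does not decrease $\V$, we have $\V(Z_2)\ge4\V(Z)$. The metric on $Z_2$ is hyperbolic on a set of volume at most $4\Vol(M)+O(m)$. The rest has bounded curvature and volume $O(m+\ell_0)$. Now apply (\ref{eq-perelman}).
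\end{proof}

\subsection{Proof of Theorem \ref{thm-upper}}
Let $\ell=\len(L)$. Let $L_1$ be the union of the components of $L$ which are not cores of tubes. Each of them has length at least $\mu_2$.

Call a tube \emph{visited} if $L_1$ meets it. After adjusting the radii slightly, we may assume that $L_1$ is transverse to the boundaries of the tubes. For a visited tube $T$, let $k_T$ be the number of arcs of $L_1\cap T$, and let $\ell_T$ be their total length. Since lifts of tubes are convex and at distance at least $1$,
\begin{equation}\label{eq-budget}
\sum_T(\ell_T+k_T)\le\ell .
\end{equation}
Define $M^-$ using the cores which belong to $L$ and the cores of the visited tubes. Then $\ell_0\lesssim\ell$.

If $L_1$ is empty, then Lemma \ref{lem-local} with $m=0$ gives $\Vol(M\setminus L)\le\Vol(M)+O(\ell)$, and we are done. So assume $L_1\ne\emptyset$. Then $\ell\ge\mu_2$, and it suffices to bound the increase by $O(e^{\ell/3})$.

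\smallskip
\emph{A larger link.} In Klein charts the boundary of a tube is a quadric. On each visited $\partial T$ choose a fibration $y$ which is $C^1$-close to $y_{e_0}$ and is semialgebraic of bounded complexity in each tetrahedron. By a small isotopy, make $L_1$ piecewise geodesic with corners on the tori $\partial T$, so that the hypotheses of Lemma \ref{lem-tube} hold. Let $J_T$ be the link, and $B_T$ the triangulated manifold, given by that lemma.

The $y$-pants lie in $2k_T$ annuli on $\partial T$, which we take to be narrow. The components of the complement of these annuli will be called \emph{gaps}. Let $X$ be the complement in $M$ of the link consisting of $L$, the cores of the visited tubes, the links $J_T$, and one core curve of each gap. Then
\begin{equation}\label{eq-drill}
\Vol(M\setminus L)\le\V(X).
\end{equation}

The manifold $X$ is irreducible. Indeed, a sphere in $X$ bounds a ball in $M$. This ball contains no core and no component of $L$. It then contains none of the other components either, since those are homotopically nontrivial in the complement of the cores. As $X$ is not a solid torus, its boundary is incompressible.

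\smallskip
\emph{A local model.} The torus $\partial T$ may have very large area, so we cannot afford to cut along all of it. Instead we cut $M^-$ open only along the narrow annuli, and remove a neighbourhood of $L_1\cap E$. We glue each $B_T$ to the $y$-pants on the side facing $E$, and we leave the original tube attached along the gaps. Call the result $Z$.

The manifold $Z$ is obtained from $X$ by gluing one copy of $\To\times[0,1]$ for each visited tube, along parallel annuli in the boundary tori of the gap curves. Together with collars of these tori, each copy forms a Seifert piece with incompressible boundary. Therefore
\begin{equation}\label{eq-same}
\V(Z)=\V(X).
\end{equation}

The set $L_1\cap E$ and the narrow annuli meet $O(\ell)$ tetrahedra, because the fibres of $y$ have bounded length. Using the Klein model, identify the union of these tetrahedra projectively with a linear complex in $\R^7$. The tetrahedra, arcs and annuli are then described by $O(\ell)$ polynomials of bounded degree.

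In a fixed dimension, a family of compact sets described by $q$ polynomials of bounded degree has a compatible triangulation with $q^{O(1)}$ simplices \cite[Theorem 5.43]{b-p-r}. Take such a triangulation, and extend it to the neighbouring tetrahedra by coning. After a bounded number of local subdivisions, we can remove a regular neighbourhood of the arcs and annuli, with the $y$-pants as subcomplexes of its boundary. Finally we attach the manifolds $B_T$ using Lemma \ref{lem-adapter}.

This presents $Z$ as in Lemma \ref{lem-local}, with
$$
m\lesssim(1+\ell)^{C}+\sum_Tk_T^{\,C}e^{\ell_T/3}\lesssim e^{\ell/3}+\sum_T\Big(e^{(\ell_T+k_T)/3}-1\Big)\lesssim e^{\ell/3}.
$$
The last step uses (\ref{eq-budget}) and the superadditivity of $e^{x/3}-1$. Combining Lemma \ref{lem-local} with (\ref{eq-drill}) and (\ref{eq-same}), we obtain
$$
\Vol(M\setminus L)\le\Vol(M)+O(e^{\ell/3}).
$$
This proves Theorem \ref{thm-upper}. \qed

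\end{document}
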